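\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}

\title[Post-critically finite endomorphisms]{Fatou and Julia sets of post-critically finite endomorphisms in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
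Let $f$ be a post-critically finite endomorphism of $\PP^k$, with no restriction on $k$ or on the singularities of the post-critical set. We prove that the Fatou set of $f$ is the union of the basins of finitely many superattracting cycles, so that $f$ has no wandering Fatou component. We also prove that every eigenvalue of a cycle is either zero or of modulus greater than one. The support of each power of the Green current is the complement of the basins of finitely many superattracting algebraic subvarieties, and Lebesgue almost every point is attracted to a minimal such subvariety. In particular the Julia set has either measure zero or non-empty interior.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For a rational map of $\PP^1$, a hypothesis on the critical orbits is often enough to describe the whole dynamics. The oldest instance is the case where all critical orbits are finite. The Fatou set then consists of the basins of finitely many superattracting cycles, all other cycles are repelling, and the Julia set is either the sphere or a set of area zero. With ``attracting'' in place of ``superattracting'', these conclusions persist under the Topological Collet--Eckmann condition \cite{PRS}.

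\medskip

Endomorphisms of $\PP^k$, $k\geq 2$, may have wandering Fatou components \cite{ABDPR}. One would like to know which hypotheses on the critical set restore the one-dimensional picture; Dujardin \cite[Question 3.2]{Du} asks for substantial families without wandering domains. Ji \cite{Ji1} gave an answer for polynomial skew products of $\CC^2$ near an attracting invariant line. If the map on the line is non-uniformly hyperbolic in a suitable sense, then the Fatou set is a union of attracting basins and the Julia set has measure zero. In that setting the invariant fibration and the attracting line are part of the data.

We treat here the basic hypothesis that involves no such structure. Let $f$ be a holomorphic endomorphism of $\PP^k$ of degree $d\geq 2$, with critical set $C_f$. It is {\em post-critically finite} (PCF) if
\[
P:=\bigcup_{n\geq 1}f^n(C_f)
\]
is an algebraic hypersurface. The study of these maps goes back to Forn\ae ss--Sibony \cite{FS} and Ueda \cite{Ue}. They are not Zariski dense when $k\geq 2$ \cite{GTV}, but there are many examples in every dimension, notably those coming from Teichm\"uller theory \cite{Ko}. To our knowledge, for $k\geq 3$ it was not known whether a PCF map can have a wandering Fatou component, or an indifferent eigenvalue.

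\medskip

Let $T$ be the Green current of $f$, and put $J_p:=\supp T^p$ for $1\leq p\leq k$. These sets are totally invariant and decrease with $p$. The set $J_1$ is the Julia set, and $J_k$ is the support of the measure of maximal entropy \cite{DS}.

\subsection{Main theorem and outline of the proof}

The part played by the attracting line in \cite{Ji1} will be taken by the following objects, which we have to find.

\begin{definition}
An irreducible subvariety $Y\subset\PP^k$ is {\em superattracting} if there are $n\geq1$ and $C>0$ such that $f^n(Y)=Y$ and
\[
\dist(f^n(x),Y)\leq C\dist(x,Y)^2\quad\text{for all }x\in\PP^k .
\]
Its {\em basin} $\cB(Y)$ is the open set of points $x$ with $\dist(f^{nj}(x),Y)\to0$ as $j\to\infty$. It is {\em minimal} if it contains no other superattracting subvariety.
\end{definition}

The space $\PP^k$ itself is superattracting. A point is superattracting exactly when it is periodic and all the eigenvalues of its cycle vanish.

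\begin{maintheorem}
Let $f$ be a PCF endomorphism of $\PP^k$. Then $f$ has finitely many superattracting subvarieties, and the following hold.
\begin{enumerate}
\item The Fatou set is the union of the basins of the superattracting cycles. In particular there is no wandering Fatou component.
\item For $0\leq p<k$, the set $\PP^k\setminus J_{p+1}$ is the union of the basins of the superattracting subvarieties of dimension at most $p$.
\item Every eigenvalue of a cycle is either zero or of modulus greater than $1$. The local unstable manifold of a periodic point is a branch of the smallest superattracting subvariety containing that point.
\item Lebesgue almost every point lies in the basin of a minimal superattracting subvariety. If all these subvarieties are points, the Julia set has measure zero. Otherwise it has non-empty interior.
\end{enumerate}
\end{maintheorem}

The last case does occur. If $[A:B]$ is a Latt\`es map of degree $d$, then $[A(x,y):B(x,y):z^d]$ is PCF, and its Julia set contains the basin of the line $\{z=0\}$.

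\medskip

The proof is a descending induction that starts from $\PP^k$. Let $Y$ be a superattracting subvariety of dimension $p\geq1$. After passing to an iterate we have $f(Y)=Y$.

\medskip
\noindent{\bf Step 1:} Let $E=E(Y)$ be the set of points of $Y$ over which the local degrees of the iterates of $f|_Y$ are unbounded; see Section 3 for the precise definition.

\begin{theorem}\label{thm:E}
The set $E$ is a proper algebraic subset of $Y$, and its irreducible components are superattracting.
\end{theorem}

The singularities of $P$ are dealt with topologically. All the iterates of $f$ are branched over the same hypersurface, so a single Whitney stratification controls all of them.

\medskip
\noindent{\bf Step 2:} We show that $f|_Y$ is expanding away from $E$.

\begin{theorem}\label{thm:shrink}
For every $\varepsilon>0$ there are $r,C>0$ and $\theta\in(0,1)$ with the following property. Let $K\subset Y$ be connected. If $f^n(K)$ has diameter at most $r$ and contains a point at distance at least $\varepsilon$ from $E$, then $\diam K\leq C\theta^n$.
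\end{theorem}

The obstruction would be a holomorphic disk on which the iterates form a normal family. We rule it out by showing that such a disk could always be enlarged. This is done in Section 4, where part (3) is deduced.

\medskip
\noindent{\bf Step 3:} Write $\cB(E)$ for the union of the basins of the components of $E$, and put
\[
J_Y:=Y\setminus\cB(E),\qquad W^s(J_Y):=\cB(Y)\setminus\cB(E).
\]
Thus $W^s(J_Y)$ is the set of points whose orbit converges to the compact set $J_Y$.

\begin{theorem}\label{thm:Jp}
The set $W^s(J_Y)$ is contained in $J_p$.
\end{theorem}

For this the expansion has to be carried from $Y$ to nearby orbits. These may come very close to critical points of $f|_Y$, but they approach $Y$ faster. Section 5 makes this precise and proves parts (1) and (2).

\medskip
\noindent{\bf Step 4:} Part (4) follows from the next statement, proved in Section 6.

\begin{theorem}\label{thm:null}
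If $E\neq\emptyset$, then $W^s(J_Y)$ has Lebesgue measure zero.
\end{theorem}

\subsection{Previous results}

For $k=2$, part (1) is due to Forn\ae ss--Sibony \cite{FS} under a Kobayashi hyperbolicity assumption and to Rong \cite{Ro} in general. The first sentence of part (3) was proved for $k=2$ by Le \cite{Le}, who raised the problem in all dimensions. Ueda \cite{Ue} and Jonsson \cite{Jo} studied maps of $\PP^2$ without periodic critical points.

The closest work in arbitrary dimension is that of Astorg \cite{As}. He obtained part (1) assuming a transversality condition on $P$ and the Kobayashi hyperbolicity of $\PP^k\setminus P$. Under a regularity condition on $P$ he also showed that post-critical finiteness passes to periodic post-critical subvarieties. Proposition \ref{prop:down} gives this with no condition.

For $k=2$, Ji \cite{Ji2} proved that $J_1\setminus J_2$ is covered by the basins of the periodic critical curves together with the stable manifolds of some saddle cycles, which he called sporadic. He excluded these cycles when the branches of $P$ are smooth and transverse. Part (3) shows that they never exist. We know of no earlier form of part (4) for $k\geq 2$.

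For skew products, the absence of wandering domains near an invariant line has been studied in \cite{Li,Ji0,Ji1,JS} when the line is attracting, and recently in \cite{Ye} when it is elliptic.

Several ideas below are borrowed. The use of bounded lifts to $\CC^{k+1}$ to control inverse branches is Ueda's \cite{Ue}. The passage from uniform to exponential shrinking follows Carleson--Jones--Yoccoz \cite{CJY}. The comparison between the rate of attraction and the size of forward images comes from Lilov \cite{Li}; see also \cite{Ji0}. The final density argument is modelled on \cite{Ji1}.

\section{Preliminaries}

We use the chordal distance on projective spaces. It is semialgebraic and at most $1$, and we set $\dist(x,\emptyset)=1$. The open $\delta$-neighborhood of a set $X$ is written $X_\delta$, and $\omega$ is the Fubini--Study form. A ball $D$ of radius at most $1/2$ is a Euclidean ball in the affine chart at its center, and $\vartheta D$ is the concentric ball scaled by $\vartheta$. The letters $C,c$ denote positive constants that may change from line to line. For basic facts on analytic sets we refer to \cite{Ch}.

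\subsection{Some technical lemmas}

Let $X\subset\PP^k$ be a subvariety of pure dimension $q$. A {\em projection} for $X$ is a linear projection $\pi$ to $\PP^q$ whose center misses $X$. Then $\pi|_X$ is finite and open, of degree $\deg X$. The next lemma collects instances of the \L ojasiewicz inequality; the retraction in (2) is a semialgebraic one \cite[Chapters 2 and 9]{BCR}.

\begin{lemma}\label{lem:loj}
There are $C>0$ and $\beta\in(0,1]$ such that the following hold for $x$ near $X$.
\begin{enumerate}
\item $\dist(x,X)\leq C\max_i|h_i(x)|^\beta$, where the $h_i$ generate the homogeneous ideal of $X$ and are evaluated at a unit vector.
\item $\dist(x,R(x))\leq C\dist(x,X)^\beta$ for a suitable continuous retraction $R$ of a neighborhood of $X$ onto $X$.
\item $\dist(x,X\cap\pi^{-1}(u))\leq C(\dist(x,X)+\dist(\pi(x),u))^\beta$ for all $u\in\PP^q$. In particular $\diam K\leq C(\diam\pi(K))^\beta$ for every connected $K\subset X$.
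\end{enumerate}
\end{lemma}

The following Schwarz lemma replaces the Koebe estimates of dimension one.

\begin{lemma}\label{lem:schwarz}
Let $A$ be an analytic space of pure dimension $p$, and $\Pi:A\to D$ a finite proper holomorphic map of degree at most $N$ onto a ball of $\CC^p$. Let $h$ be holomorphic on $A$ with $|h|\leq1$. If $0<\vartheta<1$ and $K\subset\Pi^{-1}(\vartheta D)$ is connected, then $\diam h(K)\leq4N\vartheta^{1/N}$.
\end{lemma}

\begin{proof}
We may assume that the degree is $N$ and that $D$ is centered at $0$. The characteristic polynomial $\chi_u(t)=\prod_{\Pi(a)=u}(t-h(a))$ has coefficients holomorphic in $u\in D$. For $a\in K$, the function $u\mapsto\chi_u(h(a))$ is bounded by $2^N$ and vanishes at $\Pi(a)$. Hence $|\chi_0(h(a))|\leq2^N\vartheta$. So the connected set $h(K)$ lies within $2\vartheta^{1/N}$ of the $N$ roots of $\chi_0$.
\end{proof}

Let $F$ be a homogeneous lift of $f$ to $\CC^{k+1}$ and $G=\lim d^{-n}\log\|F^n\|$. Then $G\circ F=d\,G$, and $G-\log\|\cdot\|$ is continuous and bounded off the origin. In particular $\{G=0\}$ is a compact $F$-invariant set. A {\em Fatou disk} is a holomorphic map $\Delta:\DD\to\PP^k$ that has a holomorphic lift to $\{G=0\}$. By Montel's theorem, Fatou disks form a compact family, which is invariant under composition with $f$.

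\subsection{Cone neighborhoods}

By a {\em stratification} we mean a finite Whitney stratification of $\PP^k$ by connected, smooth, locally closed algebraic subvarieties, such that $P$ is a union of strata. It can be chosen so that any further given subvariety is a union of strata \cite[Part I, Chapter 1]{GM}. Every $f^n$ is an unramified covering over the open stratum, because its critical values lie in $P$.

\begin{definition}
An open set $U$ is a {\em cone neighborhood} of $y\in U$ if $y$ has a basis of open neighborhoods $U'\subset U$ such that $U'\cap S\hookrightarrow U\cap S$ is a homotopy equivalence for every stratum $S$.
\end{definition}

\begin{lemma}\label{lem:cone}
(1) Every point of a stratum $S$ has a neighborhood $U$ which is a cone neighborhood of all the points of $U\cap S$.

(2) There is a semialgebraic function $\rho:\PP^k\to(0,1/2]$ such that $B(y,r)$ is a cone neighborhood of $y$ whenever $r\leq\rho(y)$.
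\end{lemma}

\begin{proof}
By the Thom--Mather theorem \cite{GM}, a point of $S$ has a neighborhood which is homeomorphic, compatibly with the strata, to the product of a ball of $S$ and an open cone. This gives (1).

For (2), let $\rho(y)$ be the largest $r\leq1/2$ such that $\dist(y,\cdot)$ has no critical point on any stratum in $B(y,r)\setminus\{y\}$. It is semialgebraic. It is positive because there are finitely many critical values. Thom's first isotopy lemma, applied to $\dist(y,\cdot):B(y,r)\setminus\{y\}\to(0,r)$, shows that the smaller concentric balls form the required basis.
\end{proof}

If $g$ is a finite map defined on a normal variety, its {\em local degree} $\deg_xg$ is the degree of $g$ from the germ at $x$ onto the image germ.

\begin{lemma}\label{lem:cover}
Let $S$ be a stratum, and $g:X'\to\overline S$ a finite surjective morphism from a normal irreducible variety, which is an unramified covering over $S$. Let $U$ be a cone neighborhood of $y\in\overline S$, and $W$ a connected component of $g^{-1}(U)$. Then $W$ contains exactly one preimage $x$ of $y$, and $W\cap g^{-1}(S)$ is a connected covering, with $\deg_xg$ sheets, of a component of $U\cap S$. If $X'$ is smooth, then $W$ is simply connected.
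\end{lemma}

\begin{proof}
By normality, $W^\circ=W\cap g^{-1}(S)$ is connected and dense in $W$. For $U'$ in the given basis, the inclusion $W^\circ\cap g^{-1}(U')\hookrightarrow W^\circ$ is a homotopy equivalence, since $g$ is a covering over $S$. Hence $W\cap g^{-1}(U')$ is non-empty and connected. As $U'$ shrinks, this set shrinks to the finite set $W\cap g^{-1}(y)$, which must therefore be a single point $x$. The number of sheets can be computed over $U'$, where it is $\deg_x g$.

If $X'$ is smooth, $\pi_1(W^\circ)\to\pi_1(W)$ is onto. So every loop in $W$ can be moved into an arbitrarily small neighborhood of $x$.
\end{proof}

\begin{proposition}\label{prop:down}
(1) For every stratum $S$ and every $n$, the set $f^{-n}(S)$ is a manifold and $f^n:f^{-n}(S)\to S$ is an unramified covering.

(2) Let $X$ be a subvariety of pure dimension $q\geq 1$ with $f(X)=X$. Then all the iterates of $f|_X$ are unramified coverings over a common dense Zariski open subset of $X$. If $\pi$ is a projection for $X$, there is a non-zero homogeneous polynomial $\Phi$ such that all the maps $\pi\circ f^n:X\to\PP^q$ are unramified coverings over $\{\Phi\neq0\}$.
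\end{proposition}

\begin{proof}
Take $U$ as in Lemma \ref{lem:cone}(1), and apply Lemma \ref{lem:cover} to $f^n$ and the open stratum. For each component $W$ of $f^{-n}(U)$, the map $f^n:W\cap f^{-n}(S)\to U\cap S$ is a proper holomorphic bijection onto a manifold. It is therefore biholomorphic. This proves (1).

For (2), choose the stratification so that $X$ is a union of strata, and let $X^\circ$ be the union of those of dimension $q$. Then $X\cap f^{-n}(X^\circ)$ is a closed analytic subset of pure dimension $q$ in the $q$-dimensional manifold $f^{-n}(X^\circ)$. So it is a union of components, and it covers $X^\circ$. Take $\Phi$ vanishing on $\pi(X\setminus X^\circ)$ and on the critical values of $\pi|_{X^\circ}$.
\end{proof}

\section{The set of unbounded ramification}

This section proves Theorem \ref{thm:E}. We fix a stratification. The Main Theorem is unaffected by passing to an iterate, so we assume that every periodic closure of a stratum is fixed by $f$.

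Let $Y$ be a superattracting subvariety of dimension $p\geq1$ which is the closure of a stratum $S$. Corollary \ref{cor:all} will show that there are no others of positive dimension. Fix a projection $\pi$ for $Y$. Let $\nu:\tilde Y\to Y$ be the normalization and $\tilde f$ the lift of $f|_Y$. The points of $\tilde Y$ correspond to the branches of $Y$, that is, to the irreducible components of its analytic germs. For $y\in Y$ put
\[
m(y):=\sup\{\deg_{\tilde x}\tilde f^n:\ n\geq0,\ f^n(\nu(\tilde x))=y\},\qquad E:=\{y\in Y: m(y)=\infty\}.
\]
Local degrees of $\tilde f$ are multiplicative along orbits. Hence $m$ does not change when $f$ is replaced by an iterate.

\subsection{Pull-backs of bounded degree}

\begin{lemma}\label{lem:m}
The set $E$ is a closed union of strata, disjoint from $S$, and $f(E)=E$. The function $m$ is bounded on $Y\setminus E$ by a constant $m_*$.
\end{lemma}

\begin{proof}
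By Proposition \ref{prop:down}, the map $f^n\circ\nu=\nu\circ\tilde f^n$ is a covering over $S$. Its local degrees are those of $\tilde f^n$. Let $U$ be a cone neighborhood of $y$. By Lemma \ref{lem:cover}, $m(y)$ is the supremum of the numbers of sheets of the components of the sets $(f^n\circ\nu)^{-1}(U)$. Hence $m\leq m(y)$ on $Y\cap U$, and by Lemma \ref{lem:cone}(1) the function $m$ is constant on each stratum. It equals $1$ on $S$. This gives everything but the invariance, which follows from
\[
\max_{y'\in Y\cap f^{-1}(y)}m(y')\ \leq\ m(y)\ \leq\ \deg\tilde f\cdot\max_{y'\in Y\cap f^{-1}(y)}m(y').\qedhere
\]
\end{proof}

The irreducible components of $E$ are closures of strata and are permuted by $f$. So each of them is fixed.

The function $y\mapsto\sup\{\rho(y')-\dist(y,y'):y'\in Y\setminus E\}$ is continuous and semialgebraic on $Y$, and positive off $E$. By the \L ojasiewicz inequality it is at least a constant times a power of $\dist(y,E)$. Together with Lemma \ref{lem:loj}(3), this gives $c>0$ and $M\geq1$ with the following property. For $y\in Y\setminus E$, let $D_y\subset\PP^p$ be the ball of center $\pi(y)$ and radius $c\dist(y,E)^M$. Then the component of $Y\cap\pi^{-1}(D_y)$ containing $y$ lies in $B(y,\dist(y,E)/2)$, and also in a ball $B(y',\rho(y'))$ with $y'\in Y\setminus E$.

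A {\em pull-back of order $n$ at $y$} is a component $A$ of $Y\cap(\pi\circ f^n)^{-1}(D_y)$ such that $y\in f^n(A)$.

\begin{lemma}\label{lem:pull}
There are $N\geq1$ and $C>0$, independent of $n$ and $y$, such that the following hold, with $\alpha=1/N$.
\begin{enumerate}
\item For every pull-back $A$ of order $n$ at $y$, the map $\pi\circ f^n:A\to D_y$ has degree at most $N$.
\item The inclusion $A\subset\PP^k$ has a holomorphic lift $\sigma:A\to\CC^{k+1}$ with $|G\circ\sigma|\leq Cd^{-n}$.
\item If $K\subset Y$ is connected and $y\in f^n(K)\setminus E$, then
\[
\diam K\leq C\left(\frac{\diam f^n(K)}{\dist(y,E)^M}\right)^{\alpha}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=B(y',\rho(y'))$ be as above, and let $W$ be the component of $f^{-n}(B)$ containing $A$. By Lemma \ref{lem:cover}, $W$ is simply connected and contains a single preimage $x'$ of $y'$. By the same lemma applied to $f^n\circ\nu$, each component of $\nu^{-1}(W)$ contains a point of $\nu^{-1}(x')$ and has at most $m_*$ sheets. Since $Y$ has at most $\deg Y$ branches at $x'$, (1) holds with $N=m_*(\deg Y)^2$.

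Let $s:B\to\CC^{k+1}$ be a holomorphic section with $1\leq\|s\|\leq2$. As $W$ is simply connected, there is a section $\sigma$ over $W$ with $F^n\circ\sigma=s\circ f^n$. This gives (2).

Statement (3) is trivial unless the quotient is small. In that case $K$ lies in a pull-back at $y$, and we apply Lemma \ref{lem:schwarz} to the coordinates of $\sigma$.
\end{proof}

\subsection{Superattraction}

For every $Q$ and all sufficiently large $n$ we have
\begin{equation}\label{eq:Q}
\dist(f^n(x),Y)\leq C_n\dist(x,Y)^Q .
\end{equation}

\begin{lemma}\label{lem:vanish}
Let $X$ be a subvariety and $Q$ an integer such that $\dist(f^n(x),X)\leq C\dist(x,X)^Q$ for all $x$. Let $X_1,X_2$ be branches of $X$ with $f^n(X_1)=X_2$. If a holomorphic germ $h$ vanishes on $X_2$, then $h\circ f^n$ vanishes to order at least $Q$ at every point of $X_1$.
\end{lemma}

\begin{proof}
For generic $w\in X_1$, the sets $X$ and $X_2$ coincide near $f^n(w)$. Thus for $x$ near $w$ we have $|h(f^n(x))|\leq C\dist(f^n(x),X)\leq C\dist(x,w)^Q$. So the derivatives of $h\circ f^n$ of order less than $Q$ vanish on a dense subset of $X_1$.
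\end{proof}

We use the strong approximation theorem of Wavrik \cite{Wa}, in the following form. Given $p$ and germs $h_1,\dots,h_s$ on $(\CC^k,0)$, there is an integer $Q$ such that, if $\gamma:(\CC^p,0)\to(\CC^k,0)$ satisfies $h_i\circ\gamma=O(|t|^Q)$ for all $i$, then some holomorphic germ $\gamma'$ with the same $1$-jet satisfies $h_i\circ\gamma'=0$ for all $i$.

\begin{lemma}\label{lem:rank}
For $n$ large, $Df^n$ has rank less than $p$ at every point of $E$.
\end{lemma}

\begin{proof}
Otherwise there is a component $Z$ of $E$ such that, at a very general point of $Z$, every $Df^n$ has rank at least $p$. Here very general means outside a countable union of proper subvarieties; note that the preimages in $Z$ of a very general point are again very general. Let $\tilde Z_1,\dots,\tilde Z_s$ be the components of $\nu^{-1}(Z)$ that dominate $Z$. The map $\tilde f$ sends each of them onto one of them.

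We claim that $\tilde f$ has local degree $1$ at the generic point of each periodic $\tilde Z_i$. To see this we may assume that $\tilde Z_i$ is fixed. Take a backward orbit $(\tilde z_n)_{n\geq0}$ of very general points of $\tilde Z_i$, with $\tilde f(\tilde z_{n+1})=\tilde z_n$. Let $Y_n$ be the corresponding branch of $Y$ at $z_n=\nu(\tilde z_n)$.

There is a $p$-dimensional disk through $z_n$ on which $f^n$ is an immersion. By \eqref{eq:Q} and Lemma \ref{lem:vanish}, the equations of $Y_0$ vanish on the image of this disk to an order that tends to infinity with $n$. By Wavrik's theorem, $Y_0$ contains a smooth germ of dimension $p$. Being irreducible, $Y_0$ is smooth. The same holds for every $Y_n$.

Lemma \ref{lem:vanish} also shows that, for large $n$, the image of $Df^n(z_{2n})$ is tangent to $Y_n$. Since $Df^{2n}(z_{2n})$ has rank at least $p$, the map $f^n:Y_n\to Y_0$ is a local biholomorphism. This proves the claim.

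Now let $z\in Z$ be very general, and consider a finite orbit of $\tilde f$ that ends over $z$. Its points over $E$ form a final segment. They are very general points of the $\tilde Z_i$, because the other components of $E$ are fixed and do not contain $z$. At most $s$ of them lie on non-periodic $\tilde Z_i$. Hence $m(z)\leq(\deg\tilde f)^{s+1}m_*$, which contradicts $z\in E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
Passing to an iterate, we may assume that $\bigwedge^pDf=0$ on $E$. Let $x\in Y$, with $\delta=\dist(x,E)>0$ small, and suppose that $y=f^n(x)\notin E$. Put $\tau=c\,\delta^{1/\alpha}\dist(y,E)^M$, and let $K$ be the component of $Y\cap f^{-n}(B(y,\tau))$ containing $x$. For a suitable $c$, Lemma \ref{lem:pull}(3) gives $\diam K\leq\delta$. The first $n$ images of $K$ then stay within $C_n\delta$ of $E$, so that $\|\bigwedge^pDf^n\|\leq C_n\delta^n$ on $K$.

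The set $f^n(K)$ is a closed analytic subset of pure dimension $p$ of $B(y,\tau)$, and it contains the center. By Lelong's inequality,
\[
c\,\tau^{2p}\leq\vol_{2p}(f^n(K))\leq C_n\delta^{2n}.
\]
Thus $\dist(f^n(x),E)\leq C_n\delta^{(n/p-1/\alpha)/M}$. Given $Q$, the exponent exceeds $Q$ for large $n$.

For an arbitrary $x\in\PP^k$ at distance $\delta$ from $E$, we first use \eqref{eq:Q}. A fixed iterate sends $x$ within $C\delta^Q$ of a point of $Y$, and this point is within $C\delta$ of $E$. So for every $Q$ there is $n$ such that $\dist(f^n(x),E)\leq C\dist(x,E)^Q$ on $\PP^k$.

Finally let $Z$ be a component of $E$, and let $h$ belong to its ideal. By Lemma \ref{lem:vanish}, $h\circ f^n$ vanishes to order $Q$ along $Z$, so $|h(f^n(x))|\leq C\dist(x,Z)^Q$. For $Q$ large, Lemma \ref{lem:loj}(1) shows that $Z$ is superattracting.
\end{proof}

Let $\cY$ be the smallest family that contains $\PP^k$ and contains, with each $Y$, the components of $E(Y)$. Here $E(Y)=\emptyset$ if $Y$ is a point. The members of $\cY$ are superattracting. They are closures of strata, so there are finitely many of them. After passing to an iterate, there is $\eta\in(0,1/4)$ such that for every union $X$ of members of $\cY$,
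\begin{equation}\label{eq:attr}
\dist(f(x),X)\leq\dist(x,X)^2\quad\text{whenever }\dist(x,X)\leq\eta .
\end{equation}
In particular the set $W^s(J_Y)$ is totally invariant and stays at distance at least $\eta$ from $E(Y)$.

\section{Exponential shrinking and eigenvalues}

We now fix $Y\in\cY$ of dimension $p\geq1$, and prove Theorem \ref{thm:shrink} and its first consequences.

\subsection{Absence of Fatou disks}

\begin{proposition}\label{prop:nodisk}
Every Fatou disk contained in $J_Y$ is constant.
\end{proposition}

\begin{proof}
Suppose that the family $\mathcal F$ of non-constant Fatou disks in $J_Y$ is not empty. Let $\Delta\in\mathcal F$. By Lemma \ref{lem:pull}(3), the diameters of the sets $f^n(\Delta(\frac12\DD))$ are bounded below. So every limit of the disks $f^n\circ\Delta$ belongs to $\mathcal F$.

Let $X$ be minimal among the Zariski closed sets with $f(X)\subset X$ that contain a disk of $\mathcal F$. By minimality $f(X)=X$, and the components of $X$ form a single cycle. So $X$ has pure dimension $q\geq1$. Moreover the forward orbit of any disk of $\mathcal F$ contained in $X$ is Zariski dense in $X$. Take a projection $\pi_X$ for $X$, a linear lift $\hat\pi:\CC^{k+1}\to\CC^{q+1}$ of $\pi_X$, and $\Phi$ as in Proposition \ref{prop:down}.

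Let $\Delta\in\mathcal F$ be contained in $X$, with $f^{n_j}\circ\Delta\to\Delta_\infty$. After adding a constant to the $n_j$, we may assume that $\Delta_\infty$ is not contained in $\{\Phi\circ\hat\pi=0\}$. Reparametrize so that $\Delta'(0)\neq0$ and $\Delta_\infty(0)\notin\{\Phi\circ\hat\pi=0\}$, and put $x=\Delta(0)$. For large $j$, the point $x$ is a smooth point of $X$ at which $\pi_X\circ f^{n_j}$ is a local biholomorphism.

Among the Fatou disks in $X$ with center $x$ and derivative $t\Delta'(0)$, $t>0$, there is one with $t$ maximal, by compactness. We call it $\Delta$ from now on, and we construct a larger one.

Let $\tilde\Delta$ be a lift of $\Delta$ to $\{G=0\}$, and put $u_j=\hat\pi\circ F^{n_j}\circ\tilde\Delta$. Independently of $j$ large, we have $c\leq\|u_j\|\leq C$ and $|\Phi(u_j(0))|\geq c$. Hence also $\|u_j'(0)\|\leq C$. Define
\[
u_{j,s}(\zeta)=u_j(\zeta)+s\,\zeta\,\frac{\Phi(u_j(\zeta))}{\Phi(u_j(0))}\,u_j'(0).
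\]
Then $|\Phi(u_{j,s})-\Phi(u_j)|\leq Cs|\Phi(u_j)|$ for $0\leq s\leq 1$. So there is $s_0>0$, independent of $j$, such that for $0\leq s\leq s_0$ the functions $\Phi(u_{j,s})$ and $\Phi(u_j)$ have the same zeros, and $c/2\leq\|u_{j,s}\|\leq2C$.

Outside these zeros, lift the homotopy $s\mapsto[u_{j,s}]$ through the covering $\pi_X\circ f^{n_j}$, starting from $\Delta$. At $s=s_0$ we obtain a holomorphic map $\Delta_j$ to $X$. It extends across the zeros because $\pi_X\circ f^{n_j}$ is finite. Since $u_{j,s}(0)=u_j(0)$ and $u_{j,s}'(0)=(1+s)u_j'(0)$, we have
\[
\Delta_j(0)=x,\qquad\Delta_j'(0)=(1+s_0)\Delta'(0).
\]
Choose a lift $\tilde\Delta_j$ with $\hat\pi\circ F^{n_j}\circ\tilde\Delta_j=u_{j,s_0}$. On the cone over $X$, the function $\|\hat\pi(\cdot)\|$ is comparable to the norm. Therefore $|G\circ\tilde\Delta_j|\leq Cd^{-n_j}$. A subsequence of $(\Delta_j)$ converges to a Fatou disk in $X$ with center $x$ and derivative $(1+s_0)\Delta'(0)$. This contradicts maximality.
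\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shrink}]
We may assume $\varepsilon\leq\eta$. Choose $r\leq\varepsilon/2$ so small that $\pi$ maps $Y\cap\overline B(y,r)$ into $\frac14D_y$ whenever $\dist(y,E)\geq\varepsilon$. Let $s_n$ be the supremum of the diameters of the sets $K$ in the statement.

We first show that $s_n\to0$. Otherwise there are such sets $K_j$, with diameters bounded below, contained in pull-backs $A_j$ of order $n_j\to\infty$ at points $y_j\to y\notin E$. Let $\sigma_j$ be the lifts given by Lemma \ref{lem:pull}. Put $D=\frac12D_y$, and choose a ball $D_0\subset D$ over which all the maps $\pi\circ f^n|_Y$ are unramified. After extraction, the $A_j$ have the same number of sheets $\phi_{j,i}:D_0\to A_j$, and each sequence $\sigma_j\circ\phi_{j,i}$ converges to a map $\tilde\phi_i:D_0\to\{G=0\}$.

The sets $f^{n_j}(A_j)$ stay away from $E$, while the iterates converge to $E$ locally uniformly on $\cB(E)$. Hence $[\tilde\phi_i]$ takes its values in $J_Y$. By Proposition \ref{prop:nodisk} it is constant. So is $\tilde\phi_i$, because $G\circ\tilde\phi_i=0$. By Vitali's theorem, the characteristic polynomial of each coordinate of $\sigma_j$ converges, locally uniformly on $D$, to a polynomial with constant coefficients. The $K_j$ are connected and lie over a fixed compact subset of $D$. Thus $\diam K_j\to0$, a contradiction.

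Next we show that $s_{n+l}\leq s_n/2$ for some $l$ and all large $n$, which gives the theorem. By Lemma \ref{lem:loj}(3), there is $r_1>0$ such that the components of the preimage in $Y$ of any ball of radius $r_1$ in $\PP^p$ have diameter at most $r$. Let $K$ be as in the definition of $s_{n+l}$. Then $\diam f^n(K)\leq s_l$. By \eqref{eq:attr}, $f^n(K)$ contains a point $y$ with $\dist(y,E)\geq\varepsilon$.

For $l$ large, $K$ lies in a component $A$ of $Y\cap(\pi\circ f^n)^{-1}(B(\pi(y),r_1))$. We have $\diam A\leq s_n$, and the degree of $A$ is at most $N$ if $r_1$ is small. For large $n$ we may apply Lemma \ref{lem:schwarz} to affine coordinates centered at a point of $A$. This gives $\diam K\leq C(s_l/r_1)^\alpha s_n$, and it remains to take $l$ large.
\end{proof}

\subsection{Consequences}

\begin{lemma}\label{lem:exact}
Let $\tilde y\in\nu^{-1}(J_Y)$ and $\tilde w\in\tilde Y\setminus\nu^{-1}(E)$. There are points $\tilde y_n\to\tilde y$ with $\tilde f^n(\tilde y_n)=\tilde w$. Consequently:
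\begin{enumerate}
\item if $E\neq\emptyset$, then $Y\cap\cB(E)$ is dense in $Y$;
\item $\nu^{-1}(J_Y)$ is contained in the support of the measure $\nu^*T^p$;
\item a superattracting subvariety that meets $J_Y$ contains $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\tilde Y\setminus\nu^{-1}(E)$ is connected, and it contains the compact invariant set $\nu^{-1}(J_Y)$. So $\tilde f^n(\tilde y)$ can be joined to $\tilde w$ by a chain of boundedly many small connected open sets, taken from a fixed finite collection that stays away from $\nu^{-1}(E)$. The map $\tilde f^n$ is finite and open, so each component of the preimage of such a set maps onto it. Hence the chain lifts to a chain starting at $\tilde y$. By Theorem \ref{thm:shrink} and the finiteness of $\nu$, the lifted chain shrinks to $\tilde y$. This gives the points $\tilde y_n$.

For (1), take $\tilde w$ over $\cB(E)\setminus E$. For (2), note that $\nu^*T^p$ is a non-zero measure. It does not charge proper subvarieties, since $T$ has continuous potentials, and its support is backward invariant. Take $\tilde w$ in this support. For (3), let $X$ be superattracting with $\nu(\tilde y)\in X$. Then $\nu(\tilde w)=f^n(\nu(\tilde y_n))$ is arbitrarily close to $X$, for every $\tilde w$ as above.
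\end{proof}

\begin{corollary}\label{cor:all}
Every superattracting subvariety belongs to $\cY$. A member $Y$ of $\cY$ is minimal if and only if $E(Y)=\emptyset$.
\end{corollary}

\begin{proof}
Let $X$ be superattracting, and let $Y\in\cY$ be of least dimension among the members containing $X$. Then $X\not\subset E(Y)$. As $X$ is compact and periodic, it is not contained in $\cB(E(Y))$ either. So $X$ meets $J_Y$, and $X=Y$ by Lemma \ref{lem:exact}(3). The second assertion follows from the same lemma and Theorem \ref{thm:E}.
\end{proof}

\begin{proof}[Proof of part (3) of the Main Theorem]
Let $z$ be periodic, and let $Y\in\cY$ be of least dimension among the members containing $z$. Then $z\in J_Y$. By Lemma \ref{lem:exact}(3), $Y$ is the smallest superattracting subvariety containing $z$. If $Y$ is a point there is nothing to prove. Otherwise, after passing to an iterate, we may assume that $f$ fixes $z$ and that $\tilde f$ fixes a point $\tilde z\in\nu^{-1}(z)$.

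Since $m(z)<\infty$, we have $\deg_{\tilde z}\tilde f=1$. Let $B$ be a small ball centered at $z$, and $W_n$ the component of $(f^n\circ\nu)^{-1}(B)$ containing $\tilde z$. By Lemma \ref{lem:cover} and normality, $\tilde f^n:W_n\to W_0$ is an isomorphism. By Theorem \ref{thm:shrink}, its inverse converges to $\tilde z$ uniformly. Let $\tilde\fm$ be the maximal ideal of $\mathcal O_{\tilde Y,\tilde z}$. It follows that, for every $j$, all the eigenvalues of $\tilde f^*$ on $\tilde\fm/\tilde\fm^j$ have modulus greater than $1$.

Let $\fm$ be the maximal ideal of $\mathcal O_{\PP^k,z}$, and $\fp$ the ideal of the branch of $Y$ defined by $\tilde z$. By Lemma \ref{lem:vanish}, $f^*$ is nilpotent on $(\fp+\fm^2)/\fm^2$. By the Artin--Rees lemma, $\fm/(\fp+\fm^2)$ is an $f^*$-equivariant subquotient of $\tilde\fm/\tilde\fm^j$ for $j$ large. Hence every eigenvalue of $f^*$ on $\fm/\fm^2$ is zero or of modulus greater than $1$.

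The local unstable manifold of $z$ consists of the points that have a backward orbit staying near $z$ and converging to $z$. It contains the branch defined by $\tilde z$, and it is contained in $Y$ by \eqref{eq:attr}. Being smooth, it coincides with that branch.
\end{proof}

Post-critical finiteness is preserved by the field automorphisms of $\CC$. So part (3) also shows that all eigenvalues of cycles are algebraic numbers: a transcendental one could be conjugated into the punctured unit disk.

\section{Orbits attracted to a superattracting subvariety}

The aim of this section is Theorem \ref{thm:Jp}. Fix $Y\in\cY$ of dimension $p\geq1$, with its projection $\pi$ and the retraction $R$ of Lemma \ref{lem:loj}.

By Lemma \ref{lem:pull}, there are $r_0,C_0>0$ with the following property. Suppose that $K\subset Y$ is connected, and that $f^n(K)$ has diameter at most $r_0$ and contains a point at distance at least $\eta/2$ from $E$. Then
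\begin{equation}\label{eq:holder}
\diam K\leq C_0(\diam f^n(K))^\alpha,\quad\text{and $f^n|_K$ is generically at most $N$-to-one}.
\end{equation}
These constants do not depend on $n$. Put $a=2/\alpha$, and choose $l$ such that
\[
Q:=2^l>\max(a,N).
\]
Let $g=f^l$, and let $L\geq2$ be a Lipschitz constant for $g$. Fix $\tau_0>0$ small, then $\delta_0>0$ much smaller, and set
\[
\tau_m=\tau_0^{a^m},\qquad\delta_m=\delta_0^{Q^m}.
\]
By \eqref{eq:attr}, $g^m(Y_{\delta_0})\subset Y_{\delta_m}$. Since $Q>a$, any fixed positive power of $\delta_m$ is much smaller than any fixed power of $\tau_{m+1}$, uniformly in $m$, once $\delta_0$ is small enough.

Let $x\in W^s(J_Y)$ be so close to $Y$ that some unitary map $\kappa$, moving all points by less than $\delta_0$, satisfies $x\in\kappa(Y)$. Every orbit in $W^s(J_Y)$ contains such points. Put
\[
\Gamma=\kappa(Y),\qquad x_m=g^m(x).
\]
The maps $\pi\circ g^m:\Gamma\to\PP^p$ are finite and open. The next proposition says that a tiny piece of $\Gamma$ around $x$ has an image which is large compared with its distance to $Y$.

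\begin{proposition}\label{prop:sheet}
There are balls $D_m\subset\PP^p$, of center $\pi(x_m)$ and radius $t_m\to 0$, such that $\log(1/t_m)=o(Q^m)$ and the component $\Gamma_m$ of $\Gamma\cap(\pi\circ g^m)^{-1}(D_m)$ containing $x$ satisfies
\[
\diam\Gamma_m\leq e^{-m^2/2}\quad\text{for large }m .
\]
\end{proposition}

\begin{proof}
Put $\psi_m=R\circ g^m:\Gamma\to Y$. This map is within $C\delta_m^\beta$ of $g^m$. We use the topological degree of a proper continuous map from an open subset of $\Gamma$ to an open subset of $Y$. It is defined at smooth points of $Y$ by pushing forward the fundamental class in Borel--Moore homology. It is locally constant, invariant under proper homotopies, and satisfies the usual formula for compositions.

We construct decreasing open neighborhoods $\Omega_m$ of $x$ in $\Gamma$ such that
\begin{equation}\label{eq:ind}
\psi_m:\Omega_m\to Y\cap B(x_m,\tau_m)\ \text{ is proper, with }\ |\deg|\leq N^m .
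\end{equation}
The map $\psi_0$ is homotopic to $\kappa^{-1}$, so it has degree $1$. We take $\Omega_0=\psi_0^{-1}(B(x,\tau_0))$.

Suppose that $\Omega_m$ is given. Let $K$ be the component of $Y\cap g^{-1}(B(x_{m+1},2\tau_{m+1}))$ containing $\psi_m(x)$. By \eqref{eq:holder} we have $\diam K\leq4C_0\tau_m^2$. So $K$ is relatively compact in $B(x_m,\tau_m)$. Put $\Omega'=\Omega_m\cap\psi_m^{-1}(K)$. Then $g\circ\psi_m$ maps $\Omega'$ properly to $Y\cap B(x_{m+1},2\tau_{m+1})$. Its degree at a generic point $w$ is
\[
\sum_{y\in K\cap g^{-1}(w)}\deg(\psi_m|_{\Omega_m},y),
\]
which is at most $N^{m+1}$ in absolute value.

Let $R_s$ be the geodesic homotopy from the identity to $R$. The maps $R\circ g\circ R_s\circ g^m$ form a homotopy in $Y$ from $\psi_{m+1}$ to $g\circ\psi_m$. It moves points by at most $C\delta_m^{\beta^2}<\tau_{m+1}$, so the image of $\partial\Omega'$ never meets $B(x_{m+1},\tau_{m+1})$. Hence \eqref{eq:ind} holds for
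\[
\Omega_{m+1}=\Omega'\cap\psi_{m+1}^{-1}(B(x_{m+1},\tau_{m+1})).
\]

We repeat the argument once more, with $\pi$ in place of $g$. Let $D_m'$ be the ball of center $\pi(x_m)$ and radius $\tau_m^{2/\beta}$. By Lemma \ref{lem:loj}(3), the component $K$ of $Y\cap\pi^{-1}(2D_m')$ containing $\psi_m(x)$ is relatively compact in $B(x_m,\tau_m)$. The maps $\pi\circ\psi_m$ and $\pi\circ g^m$ are $C\delta_m^\beta$-close. Therefore $\pi\circ g^m$ maps
\[
A_m=\Omega_m\cap\psi_m^{-1}(K)\cap(\pi\circ g^m)^{-1}(D_m')
\]
properly to $D'_m$, with degree at most $N_m=N^m\deg Y$. This map is holomorphic, so its degree is its number of sheets.

Let $D_m=e^{-m^2N_m}D_m'$. Then $\log(1/t_m)=O(m^2N^m+a^m)=o(Q^m)$. The set $A_m$ is a union of components of $\Gamma\cap(\pi\circ g^m)^{-1}(D'_m)$, so it contains $\Gamma_m$. Lemma \ref{lem:schwarz}, applied to affine coordinates on $\Omega_0$, gives $\diam\Gamma_m\leq CN_me^{-m^2}$.
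\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Jp}]
By total invariance it suffices to treat a point $x$ as above. Apply Theorem \ref{thm:shrink} with $\varepsilon=\eta/2$. Choose $n=n(m)=O(\log(1/t_m))$ such that $C\theta^{ln}\leq t_m^2$. Since $n=o(Q^m)$, we have $L^n\delta_m^\beta\to0$. Also $\delta_m^\beta\leq t_m^2$ for large $m$.

Let $\Gamma_m'$ be the component of $\Gamma\cap g^{-m-n}(B(x_{m+n},r/4))$ containing $x$. The set $\psi_m(\Gamma_m')\subset Y$ is connected, and its image under $g^n$ has diameter at most $r$. Hence $\diam g^m(\Gamma_m')\leq Ct_m^2$, and so $\Gamma_m'\subset\Gamma_m$. Thus $\Gamma_m'$ shrinks to $x$. Its image
\[
V_m=g^{m+n}(\Gamma_m')
\]
is a closed analytic subset of pure dimension $p$ of $B(x_{m+n},r/4)$. It contains the center and lies in $Y_{\delta_{m+n}}$.

Suppose that $x\notin J_p$. Then, for large $m$, the current $T^p$ vanishes near $V_m$. As $T$ has continuous potentials, regularizing $[V_m]$ shows that $T^p\wedge[V_m]=0$.

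Extract a subsequence along which $x_{m+n}\to y\in J_Y$. In affine coordinates in which $\pi$ is the first projection, take a small neighborhood $O=D\times D'$ of $y$ such that
\[
Y\cap(\overline D\times\partial D')=\emptyset,\qquad Y\cap(\{\pi(y)\}\times D')=\{y\}.
\]
Every irreducible component $Y_i$ of $Y\cap O$ contains $y$. For large $m$, the set $V_m\cap O$ is a branched covering of $D$ of some degree $e_m\geq1$. The currents $[V_m]/e_m$ have locally bounded mass in $O$. Any limit is a positive closed current of bidimension $(p,p)$, supported on $Y$, whose projection is $[D]$. By the support theorem it equals $\sum c_i[Y_i]$, with $c_i\geq0$ not all zero. Using again the continuity of the potentials, we get $\sum c_i\,T^p\wedge[Y_i]=0$. This contradicts Lemma \ref{lem:exact}(2).
\end{proof}

\begin{proof}[Proof of parts (1) and (2) of the Main Theorem]
Let $Y\in\cY$ have dimension $q\leq p$, and let $\pi$ be a projection for $Y$. Near $Y$, the form $\pi^*\omega$ differs from $\omega$ by $dd^c$ of a smooth function. So on $\cB(Y)$ the forms $d^{-n}(\pi\circ f^n)^*\omega$ converge to $T$, with locally uniform convergence of potentials. Their $(q+1)$-th powers vanish. Hence $\cB(Y)$ is disjoint from $J_{p+1}$.

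Conversely, given $x\in\PP^k$, let $Y\in\cY$ be of least dimension among the members with $x\in\cB(Y)$. Then $x\in W^s(J_Y)$. If $\dim Y\geq p+1$, Theorem \ref{thm:Jp} gives $x\in J_{p+1}$. This proves (2), and (1) is the case $p=0$.
\end{proof}

\section{The stable set $W^s(J_Y)$ has Lebesgue measure zero}

It remains to prove Theorem \ref{thm:null}. Let $Y\in\cY$ with $E\neq\emptyset$. We start with the dynamics on $Y$ itself, where volumes are taken with respect to $\omega^p$. Let $U=E_{\eta/2}$ and
\[
b_n:=\vol\{y\in Y:f^n(y)\notin U\}.
\]
This sequence is non-increasing, since $f(U)\subset U$.

\begin{lemma}\label{lem:escape}
The sequence $b_n$ tends to zero exponentially fast.
\end{lemma}

\begin{proof}
Otherwise there are $n_j\to\infty$ such that $b_{n_j-i}/b_{n_j+i}\to1$ for each fixed $i$. Consider the measures $\lambda_j=b_{n_j}^{-1}f^{n_j}_*(\omega^p|_Y)$. They satisfy $\lambda_j(Y\setminus U)=1$.

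Let $K\subset Y\setminus E$ be compact. Then $f^i(U)\cap K=\emptyset$ for some $i$. Hence $\lambda_j(K)\leq b_{n_j-i}/b_{n_j}$, which is bounded. If moreover $K\subset\cB(E)$, we can also arrange that $f^i(K)\subset U$. Then
\begin{equation}\label{eq:zero}
\lambda_j(K)\leq(b_{n_j-i}-b_{n_j+i})/b_{n_j}\longrightarrow0 .
\end{equation}
We will show that $\lambda_j\to0$ near every point $y\in Y\setminus E$. This is a contradiction, because $Y\setminus U$ is compact.

Let $B$ be a small ball centered at $y$. By Lemma \ref{lem:cover}, each component of $(f^n\circ\nu)^{-1}(B)$ is the normal extension of a connected covering, with at most $m_*$ sheets, of a component of $B\cap S$. The fundamental groups of these components are finitely generated. So only finitely many coverings occur, up to isomorphism over $B$. Resolving their singularities, we obtain connected manifolds $\hat W_1,\dots,\hat W_s$ with proper maps $q_i:\hat W_i\to Y\cap B$.

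Each component of $(f^n\circ\nu)^{-1}(B)$ is then parametrized, bimeromorphically, by one of the $\hat W_i$. This gives a holomorphic map $\phi:\hat W_i\to Y$ with $f^n\circ\phi=q_i$. Consequently
\[
\lambda_j|_B=\sum_i(q_i)_*\lambda_{j,i},\qquad\lambda_{j,i}=b_{n_j}^{-1}\sum_\phi\phi^*\omega^p ,
\]
where the last sum runs over the components of order $n_j$ parametrized by $\hat W_i$.

By Lemma \ref{lem:pull}(3), the image of each $\phi$ is small. In an affine chart centered on this image, $\omega^p$ is uniformly comparable to the Euclidean form. Thus, in local coordinates on $\hat W_i$, the density of $\lambda_{j,i}$ is uniformly comparable to a finite sum $v_j=\sum|h|^2$ of squared moduli of holomorphic functions. The functions $v_j$ and $\log v_j$ are plurisubharmonic. Since the masses are bounded, the $v_j$ are locally uniformly bounded.

By Lemma \ref{lem:exact}(1), the open set $q_i^{-1}(\cB(E))$ is dense in $\hat W_i$. On this set $v_j\to0$ locally uniformly, by \eqref{eq:zero}. A locally bounded above sequence of plurisubharmonic functions on a ball that tends to $-\infty$ on an open subset does so locally uniformly on the ball. Hence $\lambda_{j,i}\to0$ on every compact subset of $\hat W_i$. As the $q_i$ are proper, $\lambda_j\to0$ near $y$.
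\end{proof}

\begin{lemma}\label{lem:thin}
There are $C,\gamma>0$ such that for small $\delta$, the set $\pi(W^s(J_Y)\cap Y_\delta)$ has volume at most $C\delta^\gamma$ in $\PP^p$.
\end{lemma}

\begin{proof}
Let $x\in W^s(J_Y)\cap Y_\delta$. By Lemma \ref{lem:loj}(3), there is $y\in Y$ with $\pi(y)=\pi(x)$ and $\dist(x,y)\leq C\delta^\beta$. Take $n=\lfloor c\log(1/\delta)\rfloor$ with $c$ small. Then $\dist(f^n(x),f^n(y))\leq\eta/2$, and so $f^n(y)\notin U$. The volume in question is therefore at most $Cb_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
We keep the notation of Section 5. Preimages of null sets under $f$ are null. So it suffices to show that no point $x$ as in Proposition \ref{prop:sheet} is a Lebesgue density point of $W^s(J_Y)$.

Put $\rho_m=L^{-2m}$ and $B_m=B(x,\rho_m)$. For large $m$ we have $\Gamma_m\subset B_m$. The set $g^m(4B_m)$ is contained in $Y_{\delta_m}$, and its diameter tends to zero. We can thus write $H_m=\pi\circ g^m$ on $4B_m$ in affine coordinates centered at $x$ and $\pi(x_m)$.

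Since $H_m(\Gamma_m)=D_m$, some $p\times p$ minor $\mathcal J_m$ of $DH_m$ has modulus at least $c\,t_m^p$ at some point $x'\in B_m$. On the other hand $|\mathcal J_m|\leq CL^{pm}$ on $4B_m$. So $u=\log(|\mathcal J_m|/CL^{pm})$ is a non-positive plurisubharmonic function with $|u(x')|=o(Q^m)$. Apply the submean inequality on the Euclidean ball centered at $x'$ whose radius is twice that of $B_m$. It shows that the mean of $|u|$ over $B_m$ is $o(Q^m)$. As $\log(1/\delta_m)$ is a constant multiple of $Q^m$, we obtain
\begin{equation}\label{eq:jac}
\vol\big(B_m\cap\{|\mathcal J_m|<\delta_m^{\gamma/4}\}\big)=o(\vol B_m).
\end{equation}

Now slice $B_m$ by the $p$-planes parallel to the variables of $\mathcal J_m$. By B\'ezout's theorem, on each slice $H_m$ takes any given value at no more than $d^{lmp}$ isolated points. The area formula, Fubini's theorem and Lemma \ref{lem:thin} give
\[
\int_{B_m\cap W^s(J_Y)}|\mathcal J_m|^2\leq Cd^{lmp}\,\delta_m^\gamma .
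\]
Hence the part of $B_m\cap W^s(J_Y)$ where $|\mathcal J_m|\geq\delta_m^{\gamma/4}$ has volume at most $Cd^{lmp}\delta_m^{\gamma/2}=o(\vol B_m)$. Together with \eqref{eq:jac}, this shows that the density of $W^s(J_Y)$ in $B_m$ tends to zero.
\end{proof}

\begin{proof}[Proof of part (4) of the Main Theorem]
The finitely many sets $W^s(J_Y)$, $Y\in\cY$, cover $\PP^k$. By Theorem \ref{thm:null} and Corollary \ref{cor:all}, they are null unless $Y$ is minimal. If $Y$ is minimal, then $W^s(J_Y)$ is the open set $\cB(Y)$. This set lies in the Fatou set when $Y$ is a point. Otherwise it lies in the Julia set, by Theorem \ref{thm:Jp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{As} M. Astorg, {\em Dynamics of post-critically finite maps in higher dimension}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, {\em A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016).

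\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, {\em Real algebraic geometry}, Springer, 1998.

\bibitem{CJY} L. Carleson, P. Jones and J.-C. Yoccoz, {\em Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994).

\bibitem{Ch} E. M. Chirka, {\em Complex analytic sets}, Kluwer, 1989.

\bibitem{DS} T.-C. Dinh and N. Sibony, {\em Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings}, Lecture Notes in Math. 1998, Springer, 2010.

\bibitem{Du} R. Dujardin, {\em Geometric methods in holomorphic dynamics}, Proceedings of the ICM 2022; arXiv:2109.04185.

\bibitem{FS} J. E. Forn\ae ss and N. Sibony, {\em Complex dynamics in higher dimension I}, Ast\'erisque 222 (1994).

\bibitem{GTV} T. Gauthier, J. Taflin and G. Vigny, {\em Sparsity of postcritically finite maps of $\PP^k$ and beyond: a complex analytic approach}, preprint, 2023.

\bibitem{GM} M. Goresky and R. MacPherson, {\em Stratified Morse theory}, Springer, 1988.

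\bibitem{Ji0} Z. Ji, {\em Non-wandering Fatou components for strongly attracting polynomial skew products}, J. Geom. Anal. 30 (2020).

\bibitem{Ji1} Z. Ji, {\em Non-uniform hyperbolicity in polynomial skew products}, Int. Math. Res. Not. (2023).

\bibitem{Ji2} Z. Ji, {\em Structure of Julia sets for post-critically finite endomorphisms on $\PP^2$}, Math. Ann. (2023).

\bibitem{JS} Z. Ji and W. Shen, {\em The wandering domain problem for attracting polynomial skew products}, arXiv:2209.01715.

\bibitem{Jo} M. Jonsson, {\em Some properties of $2$-critically finite holomorphic maps of $\PP^2$}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem{Ko} S. Koch, {\em Teichm\"uller theory and critically finite endomorphisms}, Adv. Math. 248 (2013).

\bibitem{Le} V. T. Le, {\em Periodic points of post-critically algebraic holomorphic endomorphisms}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{Li} K. Lilov, {\em Fatou theory in two dimensions}, PhD thesis, University of Michigan, 2004.

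\bibitem{PRS} F. Przytycki, J. Rivera-Letelier and S. Smirnov, {\em Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps}, Invent. Math. 151 (2003).

\bibitem{Ro} F. Rong, {\em The Fatou set for critically finite maps}, Proc. Amer. Math. Soc. 136 (2008).

\bibitem{Ue} T. Ueda, {\em Critical orbits of holomorphic maps on projective spaces}, J. Geom. Anal. 8 (1998).

\bibitem{Wa} J. J. Wavrik, {\em A theorem on solutions of analytic equations with applications to deformations of complex structures}, Math. Ann. 216 (1975).

\bibitem{Ye} Z. Ye, {\em Hyperbolic area methods in meromorphic dynamics and elliptic polynomial skew products}, arXiv:2609.30067.

\end{thebibliography}

\end{document}
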